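\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{\bf Ball's Santal\'o-type inequality for arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every symmetric convex body $K\subseteq\R^n$ and every Borel function $\Phi\geq0$ satisfy
$$\int_K\int_{K^\circ}\Phi(\ip xy)\,dy\,dx\leq\frac{\sqrt{|K|\,|K^\circ|}}{|B_2^n|}\int_{B_2^n}\int_{B_2^n}\Phi(\ip xy)\,dy\,dx.$$
Hence ellipsoids maximize the left hand side. For $\Phi(t)=t^2$, this sharpens the inequality conjectured by Ball and proved by B\"or\"oczky, Patsalos and Saroglou. If $\Phi$ vanishes on the negative half-line, then it suffices that $K$ has its centroid at the origin.

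The same tools prove Faifman's conjecture on the volume of balls in Funk geometry. They also give stability of these inequalities and of the Blaschke-Santal\'o inequality, with exponent $2$, an absolute constant and no symmetry assumption.
\end{abstract}

\section{Introduction}

We work in $\R^n$, $n\geq2$, with origin $o$, Euclidean unit ball $B_2^n$ and unit sphere $S^{n-1}$. Volume is denoted by $|\cdot|$, and $\omega_n=|B_2^n|$. All convex bodies are assumed to contain $o$ in their interior. A convex body $K$ has gauge $\|x\|_K=\min\{t\geq0:x\in tK\}$ and polar $K^\circ=\{y:\ip xy\leq1\ \forall x\in K\}$. We call $K$ symmetric if $K=-K$, and \emph{centered} if the centroid of $K$ or that of $K^\circ$ is $o$. For a Borel function $\Phi:\R\to[0,\infty)$, put
$$v(K)=\frac{|K|\,|K^\circ|}{\omega_n^2},\qquad I_\Phi(K)=\int_K\int_{K^\circ}\Phi(\ip xy)\,dy\,dx.$$
Both quantities are $GL(n)$ invariant. The maximum of the first one is classical (see Meyer, Pajor \cite{MeP}).

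\begin{oldtheorem}[Blaschke-Santal\'o inequality]\label{BS}
A centered convex body $K$ satisfies $v(K)\leq1$, and $v(K)=1$ only if $K$ is an $o$-symmetric ellipsoid.
\end{oldtheorem}

Ball \cite{Bal} proposed a stronger inequality for symmetric bodies and verified it for unconditional ones. His conjecture was recently settled in \cite{BPS} by means of Yao-Yao partitions.

\begin{oldtheorem}[B\"or\"oczky, Patsalos, Saroglou]\label{Ball}
Let $\Phi(t)=t^2$. Every symmetric convex body $K$ satisfies $I_\Phi(K)\leq I_\Phi(B_2^n)$, and equality characterizes ellipsoids.
\end{oldtheorem}

Functional consequences of the results of \cite{BPS} appear in Langharst, Malliaris, Roysdon \cite{LMR}, and matrix and determinant forms in Li, Wan, Zhang \cite{LWZ}. Earlier, Faifman \cite{Fai} had treated the weights $t^{2j}$, $j\in\mathbb N$, for unconditional bodies. For such bodies he also proved the next inequality, which says that ellipsoids maximize the Holmes-Thompson volume of balls in the Funk metric.

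\begin{conjecture}[Faifman]\label{conj}
If the centroid of a convex body $K$ is $o$ and $0<r<1$, then
$$V_r(K):=\int_{rK}|(K-x)^\circ|\,dx\leq V_r(B_2^n).$$
\end{conjecture}

Our main result extends Theorem~\ref{Ball} to all weights. In other words, the density of $\ip xy$ on $K\times K^\circ$ is pointwise largest for the ball.

\begin{theorem}\label{main}
Let $\Phi:\R\to[0,\infty)$ be a Borel function and let $K$ be a convex body. Assume that
\begin{itemize}
\item[(i)] $K$ is symmetric, or
\item[(ii)] $K$ is centered and $\Phi=0$ on $(-\infty,0)$.
\end{itemize}
Then
\begin{equation}\label{eq-main}
I_\Phi(K)\leq\sqrt{v(K)}\,I_\Phi(B_2^n)\leq I_\Phi(B_2^n).
\end{equation}
If $0<I_\Phi(B_2^n)<\infty$, then $I_\Phi(K)=I_\Phi(B_2^n)$ exactly when $K$ is an $o$-symmetric ellipsoid.
\end{theorem}

For instance, for every real $p>-1$, ellipsoids are the only maximizers of $\int_K\int_{K^\circ}|\ip xy|^p$ among symmetric bodies, and of $\int_K\int_{K^\circ}\ip xy_+^p$ among centered bodies. Here $t_+^p$ is $t^p$ for $t>0$ and $0$ otherwise.

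The condition on $\Phi$ in (ii) cannot be dropped for any non-symmetric $K$. Indeed, in that case $\ip xy<-1$ on an open part of $K\times K^\circ$, so the moments of order $2j$ tend to infinity, while those of the ball tend to zero. We do not know whether the particular weight $t^2$ is admissible for all centered bodies. The exponent $\frac12$ of $v(K)$ is optimal in the plane (Example~\ref{hex}). In high dimensions, it cannot be replaced by $1$ even for $\Phi(t)=t^2$, by an example of Klartag \cite{Kla}.

The position of the origin enters Theorem~\ref{main} only through $v(K)$. Set
$$\Theta(K)=\max\big\{v(K),\sqrt{v(K)}\big\}.$$

\begin{theorem}\label{general}
If $\Phi\geq0$ is a Borel function vanishing on $(-\infty,0)$, then every convex body $K$ satisfies $I_\Phi(K)\leq\Theta(K)\,I_\Phi(B_2^n)$.
\end{theorem}

The same factor appears in Funk geometry.

\begin{theorem}\label{funk}
For every convex body $K$ and $0<r<1$, we have $V_r(K)\leq\Theta(K)\,V_r(B_2^n)$. In particular, Conjecture~\ref{conj} is true, and equality holds in it only for ellipsoids.
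\end{theorem}

We turn to stability. As in \cite{BPS}, let $A(K,C)=\big||K|^{-1/n}K\,\Delta\,|C|^{-1/n}C\big|$. It is shown there that for symmetric $K$, the bounds in Theorems~\ref{BS} and~\ref{Ball} improve by a factor $1-\theta_nA(K,E)^2$, where $E$ is an ellipsoid and $\theta_n>0$ depends on $n$, and that the exponent $2$ is optimal. For non-symmetric bodies, estimates in the Banach-Mazur distance, with exponents depending on $n$, are due to B\"or\"oczky \cite{Bor} and Ball, B\"or\"oczky \cite{BaB}. We remove both the symmetry and the dependence on $n$.

\begin{theorem}\label{stab}
For every centered convex body $K$, there is an $o$-symmetric ellipsoid $E$ with
$$|K|\,|K^\circ|\leq\big(1-c\,A(K,E)^2\big)\,\omega_n^2,$$
where $c=\frac1{224}$, and $c=\frac18$ if $K$ is symmetric. Consequently, in the setting of Theorem~\ref{main},
$$I_\Phi(K)\leq\Big(1-\frac c2\,A(K,E)^2\Big)I_\Phi(B_2^n),$$
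and the same estimate holds for $V_r$.
\end{theorem}

The proofs treat the order of the moment as a complex variable. On one vertical line, the normalized cosine transform is unitary, while polarity controls the growth along the real axis. Non-symmetric bodies produce poles, which we handle with Beckner's sharp Hausdorff-Young inequality. Related ideas have been used before. Bianchi, Kelly \cite{BiK} gave a Fourier analytic proof of the symmetric case of Theorem~\ref{BS}. The operators of Section~\ref{sec-cos} are standard (see \cite{Kol,Rub}), and Yaskin \cite{Yas} used interpolation of operators in the study of $k$-intersection bodies. The function $L$ of Section~\ref{sec-lap} and its relevance to Funk geometry come from \cite{Fai}.

Sections~\ref{sec-cos} and~\ref{sec-lap} contain the analytic tools. Theorems~\ref{main} and~\ref{general} are proved in Section~\ref{sec-main}, Theorem~\ref{funk} in Section~\ref{sec-funk}, and Theorem~\ref{stab} in Section~\ref{sec-stab}.

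\section{Cosine transforms}\label{sec-cos}

From now on, $v=v(K)$, $\Theta=\Theta(K)$, and $\varrho,\varrho_\circ$ are the radial functions of $K,K^\circ$. Integrals over $S^{n-1}$ refer to the rotation invariant probability measure. Thus $\int\varrho^n=|K|/\omega_n$, and
\begin{equation}\label{polar}
P(u,w):=\varrho(u)\varrho_\circ(w)\ip uw\leq1\qquad\mbox{for }u,w\in S^{n-1}.
\end{equation}
The even and odd parts of a function $f$ are $f^e$ and $f^o$. The complex variables $\lambda$ and $z$ are always related by
$$z=\lambda+\frac n2,$$
and $\HH=\{z:\Re z\geq0\}$. A function on a closed half-plane is called holomorphic if it is continuous, and holomorphic in the interior. We write $C$ for constants that may depend on $K$, and $C_n$ for positive constants that depend only on $n$.

\begin{lemma}\label{PL}
Let $H$ be holomorphic on $\{\Re z\geq a\}$ with $|H(z)|\leq Ce^{C|z|}$, and of at most polynomial growth on the real axis. If $|H|\leq m$ on the line $\Re z=a$, then $|H|\leq m$ everywhere.
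\end{lemma}

\begin{proof}
For large $k$, the function $H(z)/(z-a+1)^k$ is bounded on the sides of the two quadrants forming the half-plane. By the Phragm\'en-Lindel\"of principle, it is bounded in both. So $H$ has polynomial growth, and the same principle applies to $H$ in the half-plane.
\end{proof}

Let $\Re\lambda>-1$. By the Funk-Hecke theorem (see e.g.\ \cite{Rub}), the operator on $L^2(S^{n-1})$ with kernel $\ip uw_+^\lambda$ multiplies the spherical harmonics of degree $k$ by
$$c_k(\lambda)=\frac{\Gamma(\frac n2)\,\Gamma(\lambda+1)}{2^{\lambda+1}\,\Gamma(\frac{\lambda-k}2+1)\,\Gamma(\frac{\lambda+n+k}2)},\qquad\mbox{so that}\quad c_{k+2}(\lambda)=\frac{\lambda-k}{\lambda+n+k}\,c_k(\lambda).$$
For $z\in\HH$, let $U_z$ be the operator that multiplies the harmonics of degree $k$ by
$$\prod_{0\leq l<k,\ \ l\equiv k\ ({\rm mod}\ 2)}\frac{\lambda-l}{\lambda+n+l}.$$
Every factor has modulus at most $1$ on $\HH$. Hence $\|U_z\|\leq1$, and $z\mapsto U_zf$ is holomorphic on $\HH$ for each $f\in L^2(S^{n-1})$. For $\Re\lambda>-1$, we have
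\begin{equation}\label{FH}
\int\ip uw_+^\lambda f(u)\,du=c_0(\lambda)\,U_zf^e(w)+c_1(\lambda)\,U_zf^o(w).
\end{equation}
With $f_z=\varrho^{n+\lambda}$ and $g_z=\varrho_\circ^{n+\lambda}$, define
$$J_e(z)=\int(U_zf_z^e)\,g_z^e,\qquad J_o(z)=\int(U_zf_z^o)\,g_z^o,\qquad q(z)=\frac{c_1(\lambda)}{c_0(\lambda)}=\frac{\Gamma(\frac\lambda2+1)\,\Gamma(\frac{\lambda+n}2)}{\Gamma(\frac{\lambda+1}2)\,\Gamma(\frac{\lambda+n+1}2)},$$
and $J=J_e+qJ_o$. The functions $J_e$ and $J_o$ are holomorphic on $\HH$ and real on the real axis. For $\Re\lambda>-1$, polar coordinates and \eqref{FH} give
\begin{equation}\label{moments}
\int_K\int_{K^\circ}\ip xy_+^\lambda=M(\lambda)J(z),\qquad\int_K\int_{K^\circ}|\ip xy|^\lambda=2M(\lambda)J_e(z),
\end{equation}
where, by the duplication formula,
\begin{equation}\label{M}
M(\lambda)=\int_{B_2^n}\int_{B_2^n}\ip xy_+^\lambda=\Big(\frac{n\omega_n}{n+\lambda}\Big)^2c_0(\lambda)=\frac{C_n\,\Gamma(\frac{\lambda+1}2)}{(\lambda+n)\,\Gamma(\frac{\lambda+n+2}2)}.
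\end{equation}

\begin{lemma}\label{basic}
Put $a_k=\frac n2-k$ and $N=\lfloor n/4\rfloor$.
\begin{itemize}
\item[(a)] $|J_e(i\xi)|+|J_o(i\xi)|\leq\sqrt v$ for $\xi\in\R$.
\item[(b)] The poles of $q$ in $\HH$ are simple and lie at $a_2,a_4,\dots,a_{2N}$, and $q$ vanishes at $a_1,a_3,\dots,a_{2N-1}$. If $4\nmid n$, then $|q(i\xi)|\leq1$. If $4\mid n$, then $|q(i\xi)|=\coth(\pi|\xi|/2)$.
\item[(c)] $J$ is bounded on $\{z\in\HH:|z|\geq n\}$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{CS}
|J_e(z)|+|J_o(z)|\leq\|f_z^e\|_2\|g_z^e\|_2+\|f_z^o\|_2\|g_z^o\|_2\leq\|f_z\|_2\|g_z\|_2\leq Ce^{C\Re z}.
\end{equation}
For $z=i\xi$ we have $\|f_z\|_2\|g_z\|_2=\sqrt v$, which gives (a).

The zeros and poles of $q$ can be read off from its definition. If $z=i\xi$, then $\lambda+n=-\bar\lambda$, and the reflection formula yields
$$|q(i\xi)|=\left|\frac{\Gamma(1+\frac\lambda2)\,\Gamma(-\frac\lambda2)}{\Gamma(\frac{1+\lambda}2)\,\Gamma(\frac{1-\lambda}2)}\right|=\Big|\cot\Big(-\frac{\pi n}4+\frac{i\pi\xi}2\Big)\Big|.$$
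This equals $1$ for odd $n$, $\tanh(\pi|\xi|/2)$ for $n\equiv2\pmod4$, and $\coth(\pi|\xi|/2)$ for $4\mid n$.

By Stirling's formula, $q(z)\to1$ as $z\to\infty$ in $\HH$. So \eqref{CS} shows that, away from the poles of $q$, the function $J$ is bounded on vertical strips and has at most exponential growth. For $\lambda>0$, \eqref{polar} gives
$$0\leq J(z)=\frac1{c_0(\lambda)}\iint\varrho(u)^n\varrho_\circ(w)^nP(u,w)_+^\lambda\,du\,dw\leq\frac v{c_0(\lambda)}\leq C(1+\lambda)^{\frac{n-1}2}.$$
Now (c) follows from Lemma~\ref{PL} with $a=n/2$.
\end{proof}

\section{The Laplace transform of the inner product}\label{sec-lap}

Let $F(x)=e^{-\|x\|_K^2/2}$ and $G(y)=e^{-\|y\|_{K^\circ}^2/2}$. For $p>0$,
\begin{equation}\label{Fp}
\int_{\R^n}F^p=\Big(\frac{2\pi}p\Big)^{n/2}\frac{|K|}{\omega_n},
\end{equation}
and similarly for $G$. Define
$$L(s)=(2\pi)^{-n}\int_{\R^n}\int_{\R^n}F(x)G(y)e^{s\ip xy}\,dx\,dy,\qquad\Lambda(s)=(1-s^2)^{n/2}L(s).$$
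Then $\Lambda(0)=v$, and $\Lambda\equiv1$ for the ball. With $Q=\frac12(\|x\|_K^2+\|y\|_{K^\circ}^2)$, we have $-CQ\leq\ip xy\leq Q$. Therefore $L$ is holomorphic in a strip $-1/C<\Re s<1$, and
\begin{equation}\label{Lgrowth}
|L(s)|\leq v\,(1-\Re s)^{-n}\qquad\mbox{for }0\leq\Re s<1.
\end{equation}

\begin{oldtheorem}[Beckner \cite{Bec}]
Let $1<p\leq2$, $p'=p/(p-1)$ and $\hat f(\eta)=\int f(x)e^{-2\pi i\ip x\eta}dx$. Then $\|\hat f\|_{p'}\leq\big(p^{1/p}/p'^{\,1/p'}\big)^{n/2}\|f\|_p$.
\end{oldtheorem}

Let $0<|b|\leq1$ and $p=1+b^2$, so that $b^2p'=p$. Beckner's and H\"older's inequalities give
\begin{equation}\label{HY}
\frac{(1+b^2)^{n/2}}{(2\pi)^n}\left|\iint f(x)g(y)e^{ib\ip xy}\,dx\,dy\right|\leq\Big(\frac p{2\pi}\Big)^{n/p}\|f\|_p\|g\|_p.
\end{equation}

\begin{lemma}\label{halfdisc}
We have $|\Lambda(e^{i\alpha})|\leq\sqrt v$ for $0<|\alpha|\leq\frac\pi2$. Moreover, $|\Lambda|\leq\Theta$ on the half-disc $\Omega=\{s\neq1:|s|\leq1,\ \Re s\geq0\}$.
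\end{lemma}

\begin{proof}
By conjugation, we may assume that $\alpha>0$. Let $s=e^{i\alpha}$ and $\zeta=i/s$, so that $\Re\zeta=\sin\alpha$. The function $S=Q-s\ip xy$ is positively $2$-homogeneous on $\R^{2n}$, and both $S$ and $\zeta S=\zeta Q-i\ip xy$ have positive real part off the origin. Polar coordinates in $\R^{2n}$ show that $\int e^{-\zeta S}=\zeta^{-n}\int e^{-S}$. By Plancherel's theorem and \eqref{Fp},
$$|L(s)|=(2\pi)^{-n}\left|\iint F^\zeta G^\zeta e^{i\ip xy}\right|\leq(2\pi)^{-n/2}\|F^\zeta\|_2\|G^\zeta\|_2=\frac{\sqrt v}{(2\sin\alpha)^{n/2}}.$$
As $|1-s^2|=2\sin\alpha$, this is the first claim.

On the diameter of $\Omega$, \eqref{HY} and \eqref{Fp} give $|\Lambda(ib)|\leq v^{1/(1+b^2)}\leq\Theta$. In $\Omega$ we have $1-\Re s\geq\frac12|1-s|^2$. By \eqref{Lgrowth}, for each $\varepsilon>0$ the function $\Lambda(s)\exp(-\varepsilon(1-s)^{-1/2})$ tends to $0$ as $s\to1$ in $\Omega$. We apply the maximum principle to it and let $\varepsilon\to0$.
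\end{proof}

The next lemma controls $J_e$ on the interval $(0,\frac n2)$. Put
$$D(z)=\Theta-J_e(z),\qquad\gamma(z)=\Gamma\Big(\frac n4-\frac z2\Big)\Gamma\Big(\frac n4+\frac z2\Big).$$
Then $\gamma(i\xi)>0$, and Lemma~\ref{basic}(a) implies
\begin{equation}\label{ReD}
\Re D(i\xi)\geq|J_o(i\xi)|\geq0.
\end{equation}

\begin{lemma}\label{negative}
If $0<a<\frac n2$, then
$$\gamma(a)D(a)\geq\frac2\pi\int_0^\infty\frac a{a^2+\xi^2}\,\gamma(i\xi)\Re D(i\xi)\,d\xi\geq0.$$
\end{lemma}

\begin{proof}
For $b>0$, let $\psi(b)=b^{n/2}\big(\Theta(1+b^2)^{-n/2}-\Re L(ib)\big)$. By Lemma~\ref{halfdisc}, $\psi\geq0$ on $(0,1]$, and clearly $\psi(b)=O(b^{n/2})$ as $b\to0$.

Since $F$ and $\nabla F$ are square integrable, so is $(1+|\eta|)\hat F(\eta)$. By H\"older's inequality, $\hat F\in L^r$ for $r=\frac{2n}{n+1}$. Hence $|L(ib)|\leq Cb^{-n/r}\|\hat F\|_r\|G\|_{r'}$, and $\psi(b)=O(b^{-1/2})$ as $b\to\infty$. We claim that
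\begin{equation}\label{mellin}
\int_0^\infty\psi(b)\,b^{-z}\,\frac{db}b=\frac{\gamma(z)D(z)}{2\Gamma(n/2)}\qquad\mbox{for }0\leq\Re z<\frac n2.
\end{equation}
By analytic continuation and continuity, it is enough to consider real $\lambda\in(-1,0)$. The integrals $\int_0^T\cos(bt)b^{-\lambda-1}db$ are then bounded by a multiple of $|t|^\lambda$, and converge to a multiple of $|t|^\lambda$ as $T\to\infty$. By dominated convergence, $\int_0^\infty\Re L(ib)\,b^{-\lambda-1}db$ is a multiple of $\iint FG\,|\ip xy|^\lambda$. By polar coordinates and \eqref{moments}, it is thus a multiple of $J_e(z)$, with a factor independent of $K$. For the ball, the factor is seen to be
$$\int_0^\infty(1+b^2)^{-n/2}b^{-\lambda-1}\,db=\frac{\gamma(z)}{2\Gamma(n/2)}.$$
This proves \eqref{mellin}.

Since $\psi\geq0$ on $(0,1]$, we have
$$\int_0^\infty\psi(b)\,b^{-a}\,\frac{db}b\geq\int_0^\infty\psi(b)\min\{b^a,b^{-a}\}\,\frac{db}b.$$
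It remains to insert $\min\{b^a,b^{-a}\}=\frac2\pi\int_0^\infty\frac a{a^2+\xi^2}\Re(b^{-i\xi})\,d\xi$ and to use \eqref{mellin} on both sides.
\end{proof}

\section{Proof of Theorem~\ref{main} and Theorem~\ref{general}}\label{sec-main}

Let $\mathcal M$ be the class of finite functions of $\lambda\in(0,\infty)$ of the form $\int_{(0,1]}t^\lambda\,d\sigma(t)$, where $\sigma$ is a positive measure. This class is closed under sums and products. It contains the positive constants, the functions $1/(\lambda+c)$ for $c\geq0$, and, by the Beta integral, the functions $\Gamma(\frac{\lambda+c}2)/\Gamma(\frac{\lambda+c'}2)$ for $0\leq c\leq c'$.

For $n\geq3$, we will write $M\cdot(\Theta-J)$ as a product of two members of $\mathcal M$. To cancel the poles of $J$, we use the rational function
$$W(z)=\prod_{j=1}^N\frac{z^2-a_{2j}^2}{z^2-a_{2j-1}^2}=\prod_{j=1}^N\frac{(\lambda+2j)(\lambda+n-2j)}{(\lambda+2j-1)(\lambda+n-2j+1)},$$
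with $W=1$ if $N=0$. Note that $W(i\xi)\geq0$. As $a_1>a_2>\dots>a_{2N}\geq0$, the residue $r_j$ of $W$ at $a_{2j-1}$ is positive.

\begin{lemma}\label{factor1}
Let $H=W\cdot(\Theta-J)$. Then $H(z)/z^2$ belongs to $\mathcal M$.
\end{lemma}

\begin{proof}
We have $H=WD-WqJ_o$, and $Wq$ has no poles in $\HH$ by Lemma~\ref{basic}(b). So the only singularities of $H$ in $\HH$ are at most simple poles at the points $a_{2j-1}$. Their residues $d_j=r_jD(a_{2j-1})$ are non-negative by Lemma~\ref{negative}. In view of Lemma~\ref{basic}(c), the function
$$H(z)-\sum_{j=1}^N\frac{2d_jz}{z^2-a_{2j-1}^2}$$
is bounded and holomorphic on $\HH$. It is real on the real axis and has the same real part as $H$ on the imaginary axis. For real $z>\frac n2$, Poisson's formula therefore gives
$$H(z)=\sum_{j=1}^N\frac{2d_jz}{z^2-a_{2j-1}^2}+\frac2\pi\int_0^\infty\frac z{z^2+\xi^2}\Re H(i\xi)\,d\xi.$$
It follows that $H(z)/z^2=\int_0^\infty e^{-zs}\phi(s)\,ds$, where
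$$\phi(s)=\sum_{j=1}^N2d_j\,\frac{\cosh(a_{2j-1}s)-1}{a_{2j-1}^2}+\frac2\pi\int_0^\infty\frac{1-\cos\xi s}{\xi^2}\Re H(i\xi)\,d\xi.$$
By the substitution $t=e^{-s}$, it suffices to prove that $\phi\geq0$. From \eqref{ReD} we get
\begin{equation}\label{ReH}
\Re H(i\xi)\geq W(i\xi)\big(1-|q(i\xi)|\big)\Re D(i\xi).
\end{equation}
If $4\nmid n$, this is non-negative by Lemma~\ref{basic}(b), and we are done.

Let $n=4N$, so that $a_{2N-1}=1$. We have $\cosh s-1\geq s^2/2\geq(1-\cos\xi s)/\xi^2\geq0$. By \eqref{ReH}, it is thus enough to show that
\begin{equation}\label{need}
d_N\geq\frac1\pi\int_0^\infty W(i\xi)\Big(\coth\frac{\pi\xi}2-1\Big)\Re D(i\xi)\,d\xi.
\end{equation}
Write $W(z)=\frac{z^2}{z^2-1}W_1(z)$, where $W_1(z)=\prod_{l=1}^{N-1}\frac{4l^2-z^2}{(2l+1)^2-z^2}$. Then $2r_N=W_1(1)$. By Lemma~\ref{negative} with $a=1$, the estimate \eqref{need} follows from
\begin{equation}\label{need2}
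\frac{\gamma(i\xi)/W_1(i\xi)}{\gamma(1)/W_1(1)}\geq\xi^2\Big(\coth\frac{\pi\xi}2-1\Big)=\frac{\xi^2e^{-\pi\xi/2}}{\sinh(\pi\xi/2)}\qquad\mbox{for }\xi>0.
\end{equation}
The reflection formula gives
$$\frac{\gamma(z)}{W_1(z)}=4^{1-N}\,\frac{\pi z/2}{\sin(\pi z/2)}\prod_{l=1}^{N-1}\big((2l+1)^2-z^2\big).$$
Hence the left hand side of \eqref{need2} is at least $\xi/\sinh(\pi\xi/2)$, and \eqref{need2} holds because $\xi\leq e^{\pi\xi/2}$.
\end{proof}

\begin{lemma}\label{factor2}
If $n\geq3$, then $z^2M(\lambda)/W(z)$ belongs to $\mathcal M$.
\end{lemma}

\begin{proof}
Let $n\geq4$. By \eqref{M}, the function is a positive multiple of
$$\frac{z^2}{(\lambda+2)(\lambda+n-2)}\cdot\frac{(\lambda+n-1)\,\Gamma(\frac{\lambda+2N+1}2)}{\Gamma(\frac{\lambda+n+2}2)}\cdot\frac1{\lambda+n}\prod_{j=2}^N\frac1{\lambda+2j}\Big(1+\frac1{\lambda+n-2j}\Big).$$
The first two factors are equal to
$$1+\frac{a_2^2}{(\lambda+2)(\lambda+n-2)}\qquad\mbox{and}\qquad\frac{2\,\Gamma(\frac{\lambda+2N+3}2)+(n-2N-2)\,\Gamma(\frac{\lambda+2N+1}2)}{\Gamma(\frac{\lambda+n+2}2)}.$$
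Since $n\geq2N+2$, all factors lie in $\mathcal M$.

For $n=3$, the function is a positive multiple of
$$\frac{16(\lambda+\frac32)^2}{(\lambda+1)(\lambda+3)^2}=\frac1{\lambda+1}+\frac{15}{\lambda+3}-\frac{18}{(\lambda+3)^2}=\int_0^1t^{\lambda+2}\big(t^{-2}+15+18\log t\big)\,dt.$$
The last bracket is smallest at $t=\frac13$, where it equals $24-18\log3>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $\nu_K$ be the image of Lebesgue measure on $K\times K^\circ$ under $(x,y)\mapsto\ip xy$. It gives no mass to $\{0\}\cup(1,\infty)$. So we must prove that $\nu=\Theta\nu_{B_2^n}-\nu_K$ is a positive measure on $(0,1]$.

Let $n\geq3$. For $\lambda>0$, \eqref{moments} gives
$$\int_{(0,1]}t^\lambda\,d\nu(t)=M(\lambda)\big(\Theta-J(z)\big)=\frac{z^2M(\lambda)}{W(z)}\cdot\frac{H(z)}{z^2}.$$
By Lemmas~\ref{factor1} and~\ref{factor2}, this equals $\int_{(0,1]}t^\lambda\,d\sigma(t)$ for a positive measure $\sigma$. The finite measures $t\,d\nu$ and $t\,d\sigma$ on $(0,1]$ have the same moments, and hence $\nu=\sigma$ there.

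Let $n=2$. By approximation, we may assume that $\Phi$ is continuous and that $\partial K$ is smooth with positive curvature. Let $u=(\cos\theta,\sin\theta)$, let $h(\theta)=1/\varrho_\circ(u)$ be the support function of $K$, and let $\ell(\theta,\tau)$ be the length of the chord $K\cap\{\ip xu=\tau h\}$. Using polar coordinates in $K^\circ$, we obtain
\begin{equation}\label{planar}
I_\Phi(K)=\int_0^1\int_0^1\Phi(r\tau)\,T_K(\tau)\,r\,d\tau\,dr,\qquad T_K(\tau)=\int_0^{2\pi}\ell(\theta,\tau)\,\varrho_\circ(u)\,d\theta.
\end{equation}
We now use the classical argument of sweeping tangents. For $0<\tau<1$, the chord touches $\tau K$ at $\tau(hu+h'u')$, and this point divides it into parts of lengths $\ell_+$ and $\ell_-$. Each of the maps $(\theta,s)\mapsto\tau(hu+h'u')\pm su'$, $0<s\leq\ell_\pm$, is a bijection onto $K\setminus\tau K$ whose Jacobian has modulus $s$. Thus $\int_0^{2\pi}\ell_\pm^2\,d\theta=2(1-\tau^2)|K|$. Since $\int_0^{2\pi}\varrho_\circ^2\,d\theta=2|K^\circ|$, the Cauchy-Schwarz inequality gives
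$$T_K(\tau)\leq4\sqrt{(1-\tau^2)|K|\,|K^\circ|}=\sqrt v\;T_{B_2^2}(\tau).$$
Together with \eqref{planar}, this finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In both cases $K$ is centered, so $\Theta=\sqrt v\leq1$ by Theorem~\ref{BS}. Case (ii) of \eqref{eq-main} is now Theorem~\ref{general}. In case (i), the measures $\nu_K$ and $\nu_{B_2^n}$ are even, so the inequality $\nu_K\leq\sqrt v\,\nu_{B_2^n}$ extends from $[0,\infty)$ to $\R$. If $I_\Phi(K)=I_\Phi(B_2^n)\in(0,\infty)$, then $v=1$, and $K$ is an $o$-symmetric ellipsoid by Theorem~\ref{BS}. The converse follows from linear invariance.
\end{proof}

\begin{example}[Optimality of the exponent in the plane]\label{hex}
Let $K$ be a symmetric regular hexagon, so that $v=9/\pi^2<1$. Then $K^\circ$ is a dilate of $K$ rotated by $\pi/2$, and $\ell(\theta,0)=2\varrho(u')$ is proportional to $\varrho_\circ(u)$. Hence $T_K(0)=\sqrt v\,T_{B_2^2}(0)$. Formula \eqref{planar} requires no smoothness. For $\Phi=\mathbf 1_{[0,\varepsilon]}$, it shows that $I_\Phi(K)/I_\Phi(B_2^2)\to\sqrt v$ as $\varepsilon\to0$.
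\end{example}

\section{Proof of Theorem~\ref{funk}}\label{sec-funk}

For $0\leq t<1$, put
$$Y(t)=t^{n-1}\iint\frac{\varrho(u)^n\varrho_\circ(w)^n}{(1-tP(u,w))^n}\,du\,dw.$$
The radial function of $(K-x)^\circ$ at $w$ is $\varrho_\circ(w)/(1-\varrho_\circ(w)\ip xw)$. Writing $x=t\varrho(u)u$, we obtain
$$V_r(K)=n\omega_n^2\int_0^rY(t)\,dt.$$
In the integral defining $L(s)$, $0<s<1$, we substitute $x=a\varrho(u)u$ and $y=b\varrho_\circ(w)w$. Polar coordinates in the $(a,b)$-plane give
$$\int_0^\infty\int_0^\infty e^{-\frac{a^2+b^2}2+sabP}(ab)^{n-1}\,da\,db=\Gamma(n)\int_0^1\frac{\tau^{n-1}}{(1-s\tau P)^n}\,\frac{d\tau}{\sqrt{1-\tau^2}}.$$
Therefore $s^{n-1}L(s)=C_n\int_0^sY(t)(s^2-t^2)^{-1/2}\,dt$. Since $\int_t^rs\big((r^2-s^2)(s^2-t^2)\big)^{-1/2}ds=\frac\pi2$, Fubini's theorem yields
$$V_r(K)=C_n\int_0^r\frac{s^nL(s)}{\sqrt{r^2-s^2}}\,ds.$$
By Lemma~\ref{halfdisc}, $L(s)\leq\Theta(1-s^2)^{-n/2}$, while $L(s)=(1-s^2)^{-n/2}$ for the ball. This proves $V_r(K)\leq\Theta V_r(B_2^n)$. The remaining assertions follow from Theorem~\ref{BS}.\qed

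\section{Stability of Theorem~\ref{main}}\label{sec-stab}

It suffices to prove the first inequality of Theorem~\ref{stab}, as the others then follow from Theorems~\ref{main} and~\ref{funk}. Put $\delta=1-v\geq0$.

\begin{proof}[Proof of Theorem~\ref{stab} for symmetric bodies]
Exchanging the roles of $K$ and $K^\circ$, it is enough to find $E$ with $A(K^\circ,E)^2\leq8\delta$. After a linear map, we may assume that $|K|=\omega_n$ and that $\int_K\ip xw^2dx$ does not depend on $w\in S^{n-1}$. We show that $E=B_2^n$ works.

Consider the $L^2(S^{n-1})$-valued function $X(z)=\varrho_\circ^z\,U_z\varrho^{n+\lambda}$. It is holomorphic on $\HH$, grows at most exponentially, and satisfies $\|X(i\xi)\|_2\leq1$. As $\varrho$ is even, \eqref{FH} gives, for $\lambda\geq0$,
\begin{equation}\label{X}
X(z)(w)=\frac{\varrho_\circ(w)^{n/2}}{c_0(\lambda)}\int\varrho(u)^nP(u,w)_+^\lambda\,du.
\end{equation}
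By \eqref{polar}, this grows at most polynomially. Lemma~\ref{PL}, applied to $\int X(z)g$ with $\|g\|_2=1$, shows that $\|X\|_2\leq1$ on $\HH$.

The map $\zeta=\lambda/(\lambda+n)$ takes the interior of $\HH$ onto the unit disc. So $X=\sum_{j\geq0}X_j\zeta^j$ with $\sum_j\|X_j\|_2^2\leq1$. At $\lambda=0$, \eqref{X} gives $X_0=\varrho_\circ^{n/2}$, and hence $\sum_{j\geq1}\|X_j\|_2^2\leq\delta$. At $\lambda=2$, where $\zeta=\frac2{n+2}$, it gives $X=\beta\varrho_\circ^{n/2+2}$, with $\beta=\int\varrho^{n+2}\geq1$ by H\"older's inequality. By the Cauchy-Schwarz inequality,
$$\int\varrho_\circ^n\,(\beta\varrho_\circ^2-1)^2=\Big\|\sum_{j\geq1}X_j\zeta^j\Big\|_2^2\leq\frac{\delta\zeta^2}{1-\zeta^2}=\frac{4\delta}{n(n+4)}.$$
Wherever $\varrho_\circ>1$, we have $1-\varrho_\circ^{-n}\leq\frac n2(\beta\varrho_\circ^2-1)$. Thus
$$\frac{|K^\circ\setminus B_2^n|}{\omega_n}=\int\varrho_\circ^n\,(1-\varrho_\circ^{-n})_+\leq\frac n2\int\varrho_\circ^n\,|\beta\varrho_\circ^2-1|\leq\sqrt{v\delta}.$$
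The dilate of $K^\circ$ of volume $\omega_n$ contains $K^\circ$, and $v+\delta=1$. We conclude that
$$A(K^\circ,B_2^n)\leq2\Big(1-\frac{|K^\circ\cap B_2^n|}{\omega_n}\Big)\leq2\big(\delta+\sqrt{v\delta}\big)\leq\sqrt{8\delta}.\eqno\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab} for centered bodies]
We compare $K$ with the symmetric convex body $\widetilde K$ defined by
$$\|x\|_{\widetilde K}^2=\tfrac12\big(\|x\|_K^2+\|-x\|_K^2\big).$$
Let $\chi=|\widetilde K|/|K|$ and $F_-(x)=F(-x)$. By \eqref{Fp}, $\int(FF_-)^{p/2}=\chi\int F^p$ for all $p>0$. In particular, $\chi\leq1$. The main step is to prove that
\begin{equation}\label{chi}
1-\chi v\leq7\delta.
\end{equation}

Let $0<|b|\leq1$ and $p=1+b^2$. For $y_1,y_2>0$, the function $t\mapsto\big((y_1^{1/t}+y_2^{1/t})/2\big)^t$ is log-convex by H\"older's inequality, and hence convex. Comparing its values at $t=1,p,2$ for $y_1=F^p$ and $y_2=F_-^p$, we get
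$$(F^e)^p\leq(2-p)\,\frac{F^p+F_-^p}2+(p-1)\Big(\frac{F^{p/2}+F_-^{p/2}}2\Big)^2.$$
Integration gives $\|F^e\|_p^p\leq\big(1-\frac{b^2}2(1-\chi)\big)\|F\|_p^p$. Replacing $F$ by $F^e$ in the definition of $L(ib)$ produces $\Re L(ib)$. So \eqref{HY} and the inequality $t^{1/p}\leq(t+b^2)/(1+b^2)$ yield
\begin{equation}\label{diam}
\Re\Lambda(ib)\leq\Big(v-\frac{b^2}2\,v(1-\chi)\Big)^{1/p}\leq v+\frac{b^2}{1+b^2}\Big(\delta-\frac{v(1-\chi)}2\Big).
\end{equation}

The vectors $\int xF(x)\,dx$ and $\int yG(y)\,dy$ are multiples of the centroids of $K$ and $K^\circ$. As $K$ is centered, $\Lambda'(0)=0$. Therefore $(\Lambda(s)-v)(1+s^{-2})$ is holomorphic at $0$, and it is bounded on $\Omega$ by Lemma~\ref{halfdisc}. By Cauchy's theorem, its integral over $\partial\Omega$ vanishes. Taking imaginary parts, as in Carleman's formula, we obtain
$$0=\int_{-1}^1\big(\Re\Lambda(ib)-v\big)(b^{-2}-1)\,db+2\int_{-\pi/2}^{\pi/2}\big(\Re\Lambda(e^{i\alpha})-v\big)\cos\alpha\,d\alpha.$$
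In the first integral, we use \eqref{diam} and $\int_{-1}^1\frac{1-b^2}{1+b^2}\,db=\pi-2$. In the second one, Lemma~\ref{halfdisc} gives $\Re\Lambda-v\leq\sqrt v-v\leq\delta/2$. Hence
$$0\leq(\pi-2)\Big(\delta-\frac{v(1-\chi)}2\Big)+2\delta,\qquad\mbox{that is,}\qquad v(1-\chi)\leq\frac{2\pi}{\pi-2}\,\delta\leq6\delta.$$
This proves \eqref{chi}.

Since $\widetilde K^\circ\supseteq\frac12(K^\circ-K^\circ)$, the Brunn-Minkowski inequality gives $v(\widetilde K)\geq\chi v\geq1-7\delta$. By the symmetric case, $A(\widetilde K,E)\leq\sqrt{56\,\delta}$ for some $o$-symmetric ellipsoid $E$.

Finally, \eqref{Fp} applied to $K$ and to $K\cap(-K)$ shows that
$$1-\frac{|K\cap(-K)|}{|K|}=\frac{\int|F^2-F_-^2|}{2\int F^2}\leq\frac{\|F-F_-\|_2\,\|F+F_-\|_2}{2\|F\|_2^2}=\sqrt{1-\chi^2}.$$
The dilate of $\widetilde K$ of volume $|K|$ contains $\widetilde K$, which in turn contains $K\cap(-K)$. By \eqref{chi},
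$$A(K,\widetilde K)\leq2\sqrt{1-\chi^2}\leq\sqrt{8(1-\chi)}\leq\sqrt{56\,\delta}.$$
The triangle inequality now gives $A(K,E)^2\leq224\,\delta$.
\end{proof}

\end{document}
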